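# Torsion Ceresa cycles are not Zariski dense: a relative Manin–Mumford theorem for algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge3$, we prove that the moduli space $\mathcal M_g$ has a dense Zariski open subset on which every curve has a Ceresa cycle of infinite order in the Chow group. This follows from a finiteness theorem for the torsion fibres of any family of homologically trivial cycles on a principally polarized abelian scheme over $\overline{\mathbb Q}$. The proof extends Habegger's height inequality from points to cycles of any dimension, and combines it with a polynomial bound for Galois-invariant torsion in the cohomology of abelian varieties.

## 1. Introduction

We fix $\overline{\mathbb Q}\subset\mathbb C$. A cycle is *torsion* if it has finite order modulo rational equivalence. A principally polarized abelian variety is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$, and a curve is Hodge generic if its Jacobian is.

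### 1.1. The Ceresa cycle

Let $C$ be a smooth projective complex curve of genus $g\ge3$. Embed it in its Jacobian $J$ using a degree-one class $\xi$ with $(2g-2)\xi=K_C$. The Ceresa cycle is
$$\mathrm{Ce}(C)=[C]-[-1]_*[C]\in \mathrm{CH}_1(J).$$
Up to torsion it is independent of $\xi$. It is torsion exactly when the Gross–Schoen cycle is [Zh]. Its image in the primitive intermediate Jacobian defines a normal function $\nu_0$ on $\mathcal M_g$.

Let $T_g\subset\mathcal M_g(\mathbb C)$ be the set of curves with torsion Ceresa cycle. Ceresa [Ce] showed that $\nu_0$ is not torsion, so $T_g$ lies in a countable union of proper subvarieties. The question is whether finitely many suffice. The best previous results known to me are these.

* Gao–Zhang [GZ], Hain [Hai] and Kerr–Tayou [KT] found a dense open $U\subset\mathcal M_g$ in which the torsion locus of $\nu_0$ is at most *countable*. Kerr and Tayou record the expectation that the non-special isolated torsion points are finite in number.
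* By the height inequality of Gao–Zhang, $U$ can be chosen so that $T_g\cap U$ consists of algebraic points of bounded height. This gives finiteness in each bounded degree.
* In special families, a correspondence turns the cycle into a section of an abelian scheme, to which the relative Manin–Mumford theorem of Gao–Habegger [GH] applies. Two such families in genus 6 are treated in [BDDS].

**Theorem A.** *Let $g\ge3$.*

1. *The set $T_g$ is not Zariski dense in $\mathcal M_g$.*
2. *Let $S\subset\mathcal M_g$ be an irreducible subvariety over $\overline{\mathbb Q}$. Suppose that $S(\mathbb C)$ contains a Hodge generic curve and a point where $\nu_0$ has infinite order. Then $T_g\cap S$ is not Zariski dense in $S$.*
3. *Only finitely many points of $T_g$ are both Hodge generic and isolated in the torsion locus of $\nu_0$.*

### 1.2. Arbitrary cycles

Let $S$ be a smooth irreducible quasi-projective variety over $\overline{\mathbb Q}$, and let $A\to S$ be a principally polarized abelian scheme of relative dimension $g$. Let $Z$ be an integral combination of closed subschemes of $A$, each flat over $S$ of pure relative dimension $m<g$. Assume that the fibres $Z_s$ are homologous to zero.

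Put $V_s=H_{2m+1}(A_s,\mathbb Z)$. The Abel–Jacobi invariant $\nu(s)\in V_{s,\mathbb R}/V_s$ is obtained by integrating translation-invariant forms over a chain with boundary $Z_s$. Locally on $S(\mathbb C)$ it lifts to a real-analytic map $\beta$ with values in a fixed vector space $V_{\mathbb R}$. This is the *Betti map*.

For an irreducible subvariety $Y\subset S_{\mathbb C}$, let $r(Y)$ be the dimension of the real affine span of $\beta(B)$, where $B$ is a small ball in the smooth locus of $Y$. By analytic continuation it does not depend on $B$. Call $Y$ **anomalous** if
$$\dim Y>0\qquad\text{and}\qquad r(Y)\le 2\dim Y .$$
If $\nu$ is torsion at some point of an anomalous $Y$, then a multiple of $\nu|_Y$ takes values in a family of complex subtori of dimension at most $\dim Y$ (Lemma 4.1). So torsion points on such $Y$ are not unlikely intersections.

**Theorem B.** *All but finitely many $s\in S(\mathbb C)$ for which $Z_s$ is torsion lie on an anomalous subvariety.*

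For example, let $S$ be a curve. Then only finitely many $Z_s$ are torsion, unless a multiple of $\nu$ lies in a family of subtori of dimension at most one. This exception does occur for Ceresa cycles [LS].

For $m=0$, Theorem B is a form of the theorem of Gao–Habegger [GH], which built on work of Masser and Zannier. The new case is $m>0$, where intermediate Jacobians are usually not algebraic. Our hypothesis is torsion in the Chow group. We make no claim about algebraic equivalence, or about points where only $\nu(s)$ is known to be torsion.

### 1.3. Method

The key idea of Habegger's paper [Hab] is that non-degeneracy of the Betti map forces the canonical height to dominate the height of the base point. Torsion points then lie over a set of bounded height. This was extended to general abelian schemes in [DGH] and [YZ], and to Ceresa cycles in [GZ]; see [Gu] for heights of generalized Ceresa cycles. In §2 we define a canonical height $\hat h$ for cycles of every dimension and prove the following.

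**Theorem C.** *If $s\in S(\overline{\mathbb Q})$ and $Z_s$ is torsion, then $\hat h(Z_s)=0$. Suppose that $\beta$ is an immersion at some point, and let $h$ be the Weil height for a projective embedding of $S$. Then there are $\epsilon,c>0$ and a dense open $S^\circ\subset S$ such that*
$$\hat h(Z_s)\ge\epsilon\, h(s)-c\qquad\text{for all }s\in S^\circ(\overline{\mathbb Q}).$$

We pass from bounded height to finiteness by the Pila–Zannier strategy, as in [GH]. This requires large Galois orbits, which the known bounds for torsion points on abelian varieties do not give when $m>0$. The substitute is the next theorem, where $h_F$ is the stable Faltings height.

**Theorem D.** *Fix integers $g,i,p$ with $i\ne2p$. There are constants $c,\kappa$ such that, for every principally polarized abelian variety $A$ of dimension $g$ over a number field $K$, every Galois-invariant element of $H^i_{\text{ét}}(A_{\overline K},\mathbb Q/\mathbb Z(p))$ has order at most*
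$$c\,\big([K:\mathbb Q]\max\{1,h_F(A)\}\big)^\kappa .$$

## 2. The height inequality

We use the following results of Yuan and Zhang [YZ].

* (§6.1) A symmetric, rigidified, relatively ample line bundle $L$ on $A$ has a canonical nef adelic extension $\overline L$. It induces the canonical metrics on the fibres.
* (Chapter 4) Integrable adelic line bundles have Deligne pairings along flat projective morphisms. These commute with base change and carry Deligne's metric at archimedean places.
* (§5.2) If model line bundles converge to an adelic line bundle, then their geometric volumes converge to its geometric volume.

Fix such an $L$ and put $n=2m+1$. On $A\times_SA$, with coordinates $(x,y)$, set
$$\overline P=(x+y)^*\overline L-(x-y)^*\overline L .$$
For $m$-cycles $Y,Y'$ on a fibre over $\overline{\mathbb Q}$, define
$$\langle Y,Y'\rangle=(-1)^m\,\overline P^{\,n}\cdot(Y\times Y'),\qquad \hat h(Y)=\langle Y,Y\rangle ,$$
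using arithmetic intersection numbers normalized by the degree of the ground field. For $Y=[x]-[0]$ this is a positive multiple of the Néron–Tate height of $x$. The definition is modelled on the case of curves in [Zh] and [GZ].

**Lemma 2.1.** *If $Y$ is torsion, then $\langle Y,Y'\rangle=0$.*

*Proof.* By bilinearity we may assume that $Y'$ is irreducible and that $Y=\operatorname{div}f$, for a rational function $f$ on a subvariety $W$ of dimension $m+1$. Note that $\dim(W\times Y')=n$.

Apply the induction formula for heights [CT] to the section $f$ of the trivial metrized bundle on $W\times Y'$. It expresses $\overline P^{\,n}\cdot(Y\times Y')$ as a weighted sum, over the places $v$, of the integrals $\int\log|f|_v\,d\mu_v$. Here $\mu_v$ is the signed measure $c_1(\overline P)_v^n$ on $(W\times Y')_v^{\rm an}$. We show that $\mu_v=0$.

For an integer $N\ge1$, let $\overline L_\pm=(x\pm Ny)^*\overline L$. These bundles are semipositive, and the theorem of the cube gives
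$$\overline L_+-\overline L_-=N\overline P,\qquad L_++L_-=2p_1^*L+2N^2p_2^*L .$$
Expanding $(\overline L_+-\overline L_-)^n$ bounds the total variation of $\mu_v$:
$$N^{2m+1}\|\mu_v\|\le (L_++L_-)^n\cdot(W\times Y')=O(N^{2m}).$$
The last estimate holds because $\dim Y'=m$. Now let $N\to\infty$. ∎

This proves the first assertion of Theorem C. For the second we may shrink $S$. By resolution of singularities and generic smoothness, we may then write $Z_s=\sum_a n_af_{a*}[Y_{a,s}]$. Here $Y_a\to S$ is smooth and projective of relative dimension $m$, and $f_a:Y_a\to A$ is an $S$-morphism. Define
$$\overline B=(-1)^m\sum_{a,b}n_an_b\,\big\langle (f_a\times f_b)^*\overline P,\dots,(f_a\times f_b)^*\overline P\big\rangle_{Y_a\times_SY_b/S},$$
where each Deligne pairing has $n$ entries. This is an adelic line bundle on $S$, and base change gives $h_{\overline B}(s)=\hat h(Z_s)$.

The next lemma is analogous to Hain's semipositivity theorem for biextension bundles, recalled in [GZ, §2].

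**Lemma 2.2.** *The curvature $\omega$ of $\overline B$ on $S(\mathbb C)$ is smooth and semipositive. It is positive wherever $\beta$ is an immersion.*

*Proof.* Work over a small ball in $S(\mathbb C)$ and put $H=H_1(A_s,\mathbb Z)$, so that $V=\bigwedge^nH$. Let $b=(b_1,\dots,b_{2g}):A\to H_{\mathbb R}/H$ be the usual Betti coordinates. The fibres of $b$ are complex submanifolds. Hence $db$ is a complex-linear projection from $T_xA$ onto $\operatorname{Lie}A_s=H_{\mathbb R}$.

The metric of $\overline L$ is smooth, with curvature $b^*\psi$, where $\psi$ is the Riemann form and $\psi(w,iw)>0$ for $w\neq0$ (see [DGH, §2]). Therefore $c_1(\overline P)=2\sum\psi_{jk}\,db_j\wedge db'_k$, and
$$c_1(\overline P)^n=(-1)^m\,2^n\,n!\sum_{|I|=|J|=n}Q_{IJ}\,db_I\wedge db'_J .$$
Here $Q=\bigwedge^n\psi$ is an alternating form on $V_{\mathbb R}$. The curvature of a Deligne pairing is the fibre integral of the product of the curvatures. Thus
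$$\omega=2^nn!\sum Q_{IJ}\,\eta_I\wedge\eta_J,\qquad \eta_I=\int_{Z/S}db_I .$$

Over a path from $s_0$ to $s_1$, the cycles $Z_s$ sweep out a chain with boundary $Z_{s_1}-Z_{s_0}$. Integrating $db_I$ over this chain shows that $\eta_I=d\beta_I$. So for $v\in T_sS$,
$$\omega(v,iv)=2^{n+1}n!\;Q\big(d\beta(v),d\beta(iv)\big).$$

Lift $v$ to a smooth vector field along $Y_{a,s}$ and let $w$ be its image under $db\circ df_a$. We can choose the lifts so that $w$ depends complex-linearly on $v$. For an invariant $n$-form $\alpha$ of type $(p,q)$ on $A_s$, we have
$$d\beta(v)(\alpha)=\sum_a n_a\int_{Y_{a,s}}\iota_w\alpha .$$
This is complex-linear in $v$ if $(p,q)=(m+1,m)$, antilinear if $(p,q)=(m,m+1)$, and zero otherwise. Hence $d\beta(iv)=\mathsf C\,d\beta(v)$, where $\mathsf C$ is the operator on $\bigwedge^nH_{\mathbb R}$ induced by multiplication by $i$.

Finally, $Q(\cdot,\mathsf C\,\cdot)$ is the $n$-th exterior power of the inner product $\psi(\cdot,i\,\cdot)$, so it is positive definite. ∎

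*Proof of Theorem C.* We may assume $d=\dim S>0$. By the definition of an adelic line bundle, there are:

* an effective boundary divisor $\partial$ with Green function $g_\partial$;
* smooth compactifications $S_j$ of $S$;
* metrized $\mathbb Q$-line bundles $B_j$ on $S_j$ extending $B$;
* positive rational numbers $\epsilon_j\to0$,

such that
$$\Big|\log\frac{\|\cdot\|_{\overline B}}{\|\cdot\|_{B_j}}\Big|\le\epsilon_jg_\partial\ \text{ on }S(\mathbb C),\qquad h_{\overline B}\ge h_{B_j-\epsilon_j\partial}-O_j(1)\ \text{ on }S(\overline{\mathbb Q}).$$

Regard the metric of $\overline B$ as a singular metric on $B_j+\epsilon_j\partial$. Its local weights are plurisubharmonic on $S$ by Lemma 2.2, and bounded above near the boundary by the first inequality. They therefore extend plurisubharmonically. So $c_1(B_j+\epsilon_j\partial)$ contains a closed positive current with absolutely continuous part $\omega$.

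By Boucksom's theorem [Bo, Theorem 1.2], the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of any closed positive current in its class. Hence
$$\operatorname{vol}(B_j+\epsilon_j\partial)\ge\int_{S(\mathbb C)}\omega^d>0 ,$$
and this lower bound is independent of $j$.

Both sequences $B_j\pm\epsilon_j\partial$ converge to the geometric part of $\overline B$, so their volumes have the same limit. Thus $B_j-\epsilon_j\partial$ is big for some $j$. By Kodaira's lemma, its height is at least $\epsilon h-c$ outside a proper closed subset. ∎

## 3. Galois-invariant torsion classes

We prove Theorem D. Scalars act on the cohomology with nonzero weight, so a Galois image containing many scalars cannot fix a class of large order. This use of homotheties goes back to Lang, Bogomolov and Serre. We need an approximate version that is uniform in $A$, $K$ and $\ell$.

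Call a quantity *polynomially bounded* if it satisfies a bound of the shape in Theorem D. Replace $K$ by $K(A[3])$, an extension of bounded degree. Then $K$ is totally imaginary, and all elements of $\mathcal O=\operatorname{End}(A_{\overline K})$ are defined over $K$. Put $D=[K:\mathbb Q]$. Let $G_\ell\subset\mathrm{GSp}(T_\ell)$ be the image of Galois on the Tate module.

We use two theorems of Masser and Wüstholz. Explicit versions are due to Gaudron and Rémond.

* **Isogeny estimate** ([MW2], [GR1, Théorème 1.4]). If $A'$ is $K$-isogenous to $A^{2g}$, then there is a $K$-isogeny $A^{2g}\to A'$ of polynomially bounded degree.
* **Endomorphism estimate** ([MW1], [GR2]). The absolute discriminant $\Delta\geq1$ of the form $\operatorname{tr}(xy\mid H_1(A,\mathbb Q))$ on $\mathcal O$ is polynomially bounded.

The number $\Delta$ equals the discriminant of the Rosati form, because the Rosati involution of a principal polarization preserves $\mathcal O$.

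A *system of matrix units* will mean a family of nonzero matrices $e^\alpha_{ab}$ such that
$$e^\alpha_{ab}e^{\alpha'}_{a'b'}=\delta_{\alpha\alpha'}\delta_{ba'}e^\alpha_{ab'},$$
and such that the idempotents $e^\alpha=\sum_ae^\alpha_{aa}$ have sum $1$.

**Lemma 3.1.** *There is a polynomially bounded integer $\mu\ge1$ with the following property. For each $\ell$ there is a finite extension $F/\mathbb Q_\ell$, with integers $\mathfrak o$, such that the commutant of $\mathcal O$ in $\operatorname{End}(T_\ell\otimes F)$ is spanned by a system of matrix units satisfying $\mu e^\alpha_{ab}\in\mathfrak o[G_\ell]$.*

*Proof.* The first step is the argument of Tate and Faltings, made quantitative as in [MW3]. Let $R_\ell=\mathbb Z_\ell[G_\ell]$, and let $C_\ell$ be the commutant of $\mathcal O$ in $\operatorname{End}(T_\ell)$. Put $\widehat T=\prod T_\ell$. Taking columns identifies $\operatorname{End}(\widehat T)$ with the full Tate module of $A^{2g}$, with Galois acting by left multiplication.

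The subgroup $\Lambda_j=\prod R_\ell+j!\operatorname{End}(\widehat T)$ is open and Galois stable. It is therefore the Tate module of an abelian variety $K$-isogenous to $A^{2g}$. The isogeny estimate gives $\varphi_j\in\mathrm M_{2g}(\mathcal O)$ whose image is a subgroup of $\Lambda_j$ of index $M_j$, polynomially bounded independently of $j$.

This image contains $M_j\cdot1$. It is stable under left multiplication by $C_\ell$, which commutes with $\varphi_j$. Hence $M_jC_\ell\subset R_\ell+j!\operatorname{End}(T_\ell)$. Some value $M$ of $M_j$ occurs infinitely often, and $R_\ell$ is closed, so
$$MC_\ell\subset R_\ell\quad\text{for all }\ell .$$

Now choose $F$ splitting $\mathcal O\otimes\mathbb Q$, and a maximal order $\mathcal O'\supset\mathcal O\otimes\mathfrak o$. Elements of $\mathcal O'$ have integral traces, so $\Delta\mathcal O'\subset\mathcal O\otimes\mathfrak o$. The lattice $T'=\mathcal O'(T_\ell\otimes\mathfrak o)$ thus satisfies
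$$\Delta T'\subset T_\ell\otimes\mathfrak o\subset T'.$$
The ring $\mathcal O'$ is a product of matrix rings over $\mathfrak o$, and so is its commutant in $\operatorname{End}(T')$. The matrix units of this commutant satisfy $\Delta e^\alpha_{ab}\in C_\ell\otimes\mathfrak o$. Take $\mu=M\Delta$. ∎

Let $E$ be the centre of $\mathcal O\otimes\mathbb Q$. The $e^\alpha$ of Lemma 3.1 are the primitive idempotents of $E\otimes F$.

**Lemma 3.2.** *There are an integer $q\ge1$ depending only on $g$, and a subgroup $\mathcal U\subset\widehat{\mathbb Z}^\times$ of index at most $D$, with the following property. For every $u\in\mathcal U$ and every $\ell$, some $\gamma\in G_\ell$ satisfies*
$$\det(\gamma\mid\operatorname{im}e^\alpha)=u_\ell^{\,q\operatorname{rank}e^\alpha}\quad\text{for all }\alpha .$$

*Proof.* Let $\delta_\ell$ be the determinant, over $E\otimes\mathbb Q_\ell$, of the Galois action on $T_\ell\otimes\mathbb Q_\ell$. For $\tau:E\to\overline{\mathbb Q}$, let $d_\tau\le2g$ be the multiplicity of $\tau$ in $H_1(A,\overline{\mathbb Q})$.

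The $\delta_\ell$ form an $E$-rational compatible system [Ri, Ch. II], and so come from an algebraic Hecke character ([Se, Ch. III], [He]). Explicitly, there are a homomorphism of tori
$$\Phi:\operatorname{Res}_{K/\mathbb Q}\mathbb G_m\to\operatorname{Res}_{E/\mathbb Q}\mathbb G_m$$
and a character $\chi:\mathbb A_{K,f}^\times\to E^\times$ with open kernel, equal to $\Phi$ on $K^\times$, such that
$$\delta_\ell(\operatorname{rec}x)=\chi(x)\Phi(x_\ell)^{-1},\qquad|\tau\chi(x)|^2=|x|^{-d_\tau}.\tag{1}$$
Here $|x|$ is the idelic norm, $\operatorname{rec}$ sends uniformizers to arithmetic Frobenius elements, and the second formula expresses Weil's theorem on Frobenius eigenvalues. Moreover
$$\tau\Phi(x)=\prod_{\sigma:K\to\overline{\mathbb Q}}\sigma(x)^{n_{\tau\sigma}},\qquad 0\le n_{\tau\sigma}\le d_\tau ,$$
the exponents being the Hodge–Tate weights.

Call $\sigma,\sigma'$ equivalent if $n_{\tau\sigma}=n_{\tau\sigma'}$ for all $\tau$. This relation is Galois invariant. Its classes therefore correspond to the embeddings of a subfield $K_0\subset K$, of degree $k_0\le(2g+1)^{2g}$, and $\Phi=\Phi_0\circ N_{K/K_0}$. By (1),
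$$|\tau\Phi_0(a)|^2=|N_{K_0/\mathbb Q}\,a|^{d_\tau}\quad\text{for }a\in K_0^\times .\tag{2}$$
In particular, $\tau\Phi_0$ restricts to $a\mapsto a^{k_0d_\tau/2}$ on $\mathbb G_m$.

Put
$$\mathcal U=\widehat{\mathbb Z}^\times\cap K_0^\times N_{K/K_0}(\mathbb A_{K,f}^\times).$$
The norm index inequality of class field theory shows that $\mathcal U$ has index at most $[K:K_0]\leq D$.

For $u\in\mathcal U$, write $N_{K/K_0}x=au$ with $a\in K_0^\times$, and set $\zeta=\chi(x)\Phi_0(a)^{-1}\in E^\times$. Then
$$\delta_\ell(\operatorname{rec}x)=\zeta\,\Phi_0(u_\ell)^{-1}\quad\text{for every }\ell .$$
It follows that $\zeta$ is a unit at every finite place. Since $|x|=|N_{K_0/\mathbb Q}\,a|^{-1}$, formulas (1) and (2) give $|\tau\zeta|=1$ for all $\tau$. So $\zeta$ is a root of unity, of order dividing an integer $w_0$ that depends only on $g$.

The $\tau$-component of $\delta_\ell(\operatorname{rec}x^{-2w_0})$ is therefore $u_\ell^{w_0k_0d_\tau}$. Taking a further power proves the lemma with $q=w_0\cdot\big((2g+1)^{2g}\big)!$. ∎

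**Lemma 3.3.** *Let $\rho:\mathrm{GSp}_{2g}\to\mathrm{GL}_r$ be a representation over $\mathbb Z$ in which a scalar $u$ acts by $u^w$, with $w\ne0$. There is an integer $c\ge1$, depending only on $\rho$, with the following property.*

*Let $F$ be a finite extension of any $\mathbb Q_\ell$, with integers $\mathfrak o$. Let $G\subset\mathrm{GSp}_{2g}(\mathfrak o)$ be a subgroup, let $\mu,N\in\mathfrak o$, and let $u\in\mathfrak o^\times$. Suppose that:*

1. *$G$ lies in the $F$-span of a system of matrix units with $\mu e^\alpha_{ab}\in\mathfrak o[G]$;*
2. *some $\gamma\in G$ satisfies $\det(\gamma\mid\operatorname{im}e^\alpha)=u^{\operatorname{rank}e^\alpha}$ for all $\alpha$;*
3. *some primitive vector $t\in\mathfrak o^r$ is fixed by $\rho(G)$ modulo $N$.*

*Then $N$ divides $a_c:=\big(c\mu(u^c-1)\big)^c$.*

*Proof.* Suppose not. Choose a counterexample for each $c=j!$, and take their ultraproduct along a nonprincipal ultrafilter. Keep the same letters for the resulting ring, group and elements.

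Since $a_c$ divides $a_{j!}$ for $j\ge c$, the ideal $(N)$ contains no $a_c$. Any finite product of the $a_c$ divides another one. So some prime ideal contains $N$ and no $a_c$. This gives a homomorphism from $\mathfrak o$ to an algebraically closed field $k$ of characteristic zero, in which $N=0$, $\mu\ne0$, and $u$ is not a root of unity.

Let $H\subset\mathrm{GSp}_{2g,k}$ be the Zariski closure of the image of $G$. It fixes the image of $t$, which is nonzero.

In each counterexample, Nakayama's lemma shows that $\mathfrak o[G]$ is spanned by at most $4g^2$ elements of $G$. So the matrix units specialize to matrix units over $k$ in the linear span of $H$. Their ranks, being traces, are unchanged. Conversely, every $h\in G$ satisfies
$$h=\sum_{\alpha,a,b}\frac{\operatorname{tr}(h\,e^\alpha_{ba})}{\operatorname{rank}e^\alpha_{aa}}\;e^\alpha_{ab},$$
and this identity also specializes. Thus the span of $H$ is the semisimple algebra $\mathcal C=\bigoplus k\,e^\alpha_{ab}$.

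It follows that $k^{2g}$ is a faithful semisimple $H$-module, so $H$ is reductive, though possibly disconnected. As $k$ has characteristic zero, its Lie algebra $\mathfrak h\subset\mathcal C$ is a semisimple $H$-module.

Consider the homomorphism $\delta=(\det(\cdot\mid\operatorname{im}e^\alpha))_\alpha$ from $\mathcal C^\times$ to a torus. Hypothesis 2 reads $\det(\gamma e^\alpha+1-e^\alpha)=u^{\operatorname{rank}e^\alpha}$, so it holds over $k$. The closed subgroup $\delta(H)$ therefore contains $\delta(u\cdot1)$. Since $u$ has infinite order, it contains $\delta(\mathbb G_m\cdot1)$. Hence $d\delta(1)\in d\delta(\mathfrak h)$.

The map $d\delta$ is $H$-invariant, so semisimplicity gives $d\delta(\mathfrak h)=d\delta(\mathfrak h^H)$. The space $\mathfrak h^H$ lies in the centre $\bigoplus k\,e^\alpha$ of $\mathcal C$, on which $d\delta$ is injective. Therefore the identity matrix belongs to $\mathfrak h$. But then $0=d\rho(1)t=wt$, a contradiction. ∎

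*Proof of Theorem D.* The Galois module $H^i(A_{\overline K},\mathbb Z_\ell(p))$ is given by
$$\rho=\textstyle\bigwedge^i(\mathrm{std}^\vee)\otimes(\text{similitude})^p,$$
for which $w=2p-i\ne0$. The cohomology of $A$ is torsion-free. So an invariant class of order $N$ gives, for every $\ell\mid N$, a primitive vector fixed by $G_\ell$ modulo $N$.

Lemmas 3.1–3.3 show that $N$ divides $\big(c\mu(u^{qc}-1)\big)^c$ in $\widehat{\mathbb Z}$, for all $u\in\mathcal U$. Let $N_1$ be the least positive integer with $N\mid(c\mu N_1)^c$. Then $u^{qc}\equiv1\pmod{N_1}$ for all $u\in\mathcal U$.

This congruence has at most $2(qc)^{\omega(N_1)}$ solutions modulo $N_1$, where $\omega(N_1)$ is the number of prime divisors. As $\mathcal U$ has index at most $D$, Euler's function satisfies
$$\varphi(N_1)\le2D\,(qc)^{\omega(N_1)} .$$
Both $N_1/\varphi(N_1)$ and $(qc)^{\omega(N_1)}$ are $O(N_1^{1/4})$, so $N_1=O(D^2)$. Hence $N\le(c\mu N_1)^c$ is polynomially bounded. ∎

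**Corollary 3.4.** *Let $Y$ be a torsion $m$-cycle on $A_{\overline K}$ that is defined over $K$. Then the order of its Abel–Jacobi invariant is polynomially bounded.*

*Proof.* Put $p=g-m$. Bloch [Bl] constructed a canonical, hence Galois-equivariant, homomorphism
$$\mathrm{CH}^p(A_{\overline K})_{\rm tors}\to H^{2p-1}(A_{\overline K},\mathbb Q/\mathbb Z(p)).$$
The target is the torsion subgroup of the intermediate Jacobian, and under this identification the map is the Abel–Jacobi map [Bl, Proposition 3.7]. Apply Theorem D. ∎

## 4. Anomalous subvarieties

We return to the setting of §1.2. After a Tate twist, $V$ is a polarizable variation of Hodge structure of weight $-1$. The normal function $\nu$ corresponds to an admissible variation of mixed Hodge structure [Sa]
$$0\to V\to\mathcal E\to\mathbb Z(0)\to0 .$$
Let $\mathbb E_s\subset\mathcal E_{s,\mathbb C}$ be the affine space of lifts of $1$. Since $V_{\mathbb C}=V_{\mathbb R}\oplus F^0V$, there is a unique real point $e(s)$ of $\mathbb E_s$ lying in $F^0_s:=F^0\mathcal E_s$. If we take a flat integral lift of $1$ as origin, then $e(s)$ is $\beta(s)$, up to a sign convention.

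For an irreducible subvariety $Y\subset S_{\mathbb C}$, let $G_Y$ be the connected algebraic monodromy group of $\mathcal E$ on the smooth locus of $Y$. It acts on $\mathbb E$ by affine maps. Let $U_Y\subset V_{\mathbb Q}$ be its subgroup of translations. We use three results, for $Y$ smooth.

* **Normality** [An]. The group $G_Y$ is a normal subgroup of the derived generic Mumford–Tate group on $Y$. The same holds for pure variations, whose connected monodromy groups are semisimple.
* **Fixed part** [SZ]. The monodromy invariants of an admissible variation form a constant subvariation.
* **Ax–Schanuel** ([Ch], [GK]). The local period map of $Y$ takes values in one $G_Y(\mathbb C)$-orbit $\check D$ of filtrations. Let $\mathscr C$ be an irreducible analytic germ in its graph, with Zariski dense projection to $Y$. Then its Zariski closure in $Y\times\check D$ has dimension at least $\dim\mathscr C+\dim\check D$.

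**Lemma 4.1.** *On the smooth locus of $Y$, the space $U_Y$ is a subvariation of Hodge structure of $V$. The affine span of the local values of $e$ is a coset of $U_{Y,\mathbb R}$. In particular $r(Y)=\dim U_Y$.*

*Proof.* The first assertion follows from normality. The affine span is unchanged by analytic continuation. It is therefore stable under monodromy, hence under $G_Y(\mathbb R)$, hence under translation by $U_{Y,\mathbb R}$.

For the converse, pass to a finite étale cover on which the algebraic monodromy group is connected. The group $G_Y/U_Y$ is semisimple, so it has a fixed point in $\mathbb E/U_Y$. Thus the fixed part of $\mathcal E_{\mathbb Q}/U_Y$ surjects onto $\mathbb Q(0)$. This constant mixed Hodge structure has a real lift of $1$ in its $F^0$. By uniqueness, that lift equals $e(s)$ modulo $U_{Y,\mathbb R}$ for every $s$. ∎

**Lemma 4.2.** *Trivialize $\mathcal E$ over a ball $\Omega\subset S(\mathbb C)$, and let $\Gamma\subset\mathbb E$ be a complex algebraic set of dimension at most one. Let $z\mapsto(s(z),x(z))$ be a holomorphic map from a disc to $\Omega\times\Gamma$, with $s$ non-constant and $x(z)\in F^0_{s(z)}$. Then the Zariski closure $Y$ of the image of $s$ is anomalous.*

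*Proof.* Passing to a smaller disc does not change $Y$, so we may work in the smooth locus of $Y$. Let $\check D_V$ be the image of $\check D$ under restriction of filtrations to $V$. The fibres of $\check D\to\check D_V$ contain orbits of $U_{Y,\mathbb C}$. These orbits have dimension $\dim U_{Y,\mathbb C}/F^0U_Y=r(Y)/2$. Thus
$$\dim\check D\ge\dim\check D_V+r(Y)/2 .$$

Let $W\subset\check D$ be the constructible set of filtrations whose $F^0$ meets $\Gamma$. A filtration in $\check D$ is determined by its restriction to $V$ together with one point of $F^0\cap\mathbb E$. So $\dim W\le\dim\check D_V+1$.

The graph of the period map over our curve lies in $Y\times W$. Ax–Schanuel gives $\dim Y+\dim W\ge1+\dim\check D$. Combining the three inequalities yields $\dim Y\ge r(Y)/2$. ∎

Let $\operatorname{An}(S)$ be the union of the anomalous subvarieties. The use of foliations in the next proof follows [BU].

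**Lemma 4.3.** *The set $\operatorname{An}(S)$ is constructible in $S_{\mathbb C}$.*

*Proof.* By admissibility, the bundle $\mathcal E\otimes\mathcal O_S$, its connection, and its weight and Hodge filtrations are algebraic. Consider the variety of tuples $(s,x,u,t)$ with $x\in\mathbb E_s$, $u\in V_{s,\mathbb C}$ and $t\in\mathbb C$. It carries an algebraic foliation along whose leaves $x$ and $u$ are flat while $s$ and $t$ vary freely. Let $I$ be the closed subset defined by $x+tu\in F^0_s$.

Let $I'\subset I$ be the set of points at which $I$ meets the local leaf in positive dimension. We claim that $I'$ is Zariski closed. The local ring $(R,\mathfrak m)$ of that intersection has positive dimension exactly when $\dim_{\mathbb C}R/\mathfrak m^k\ge k$ for all $k$. For each $k$, this is an upper bound on the rank of a matrix formed from leafwise Taylor coefficients of the equations of $I$. These coefficients are regular functions, which proves the claim.

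By Chevalley's theorem, it now suffices to show that
$$\operatorname{An}(S)=\{s:\ (s,x,u,0)\in I'\text{ for some }x\text{ and some }u\notin F^0_s\}.$$

Suppose $s$ belongs to the right side. Take a non-constant holomorphic arc through $(s,x,u,0)$ lying in $I$ and in the leaf. Its projection to $S$ is non-constant, since $x\in F^0_s$ and $u\notin F^0_s$. Lemma 4.2, with $\Gamma=x+\mathbb Cu$, gives $s\in\operatorname{An}(S)$.

Conversely, let $s$ lie on an anomalous $Y$, and let $Y_1$ be a local analytic branch of $Y$ at $s$. By Lemma 4.1 and continuity, there is a flat subspace $U$ of dimension $r(Y)$ such that, for every $y\in Y_1$, the space $U$ is a Hodge substructure at $y$ and $e(y)-e(s)\in U_{\mathbb R}$.

Put $x=e(s)$. Choose a nonzero $u\in V_{\mathbb R}$, taking $u\in U_{\mathbb R}$ if $U\neq0$. Then $u\notin F^0_s$.

If $U=0$, then $x\in F_y^0$ for all $y\in Y_1$. If $U\neq0$, the class of $x+tu$ modulo $F_y^0$ is a holomorphic section, on $Y_1\times\mathbb C$, of the bundle $U_{\mathbb C}/F^0_yU$. This bundle has rank $r(Y)/2\le\dim Y$, so the zero set has positive dimension at $(s,0)$. In both cases $(s,x,u,0)\in I'$. ∎

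## 5. Proofs of Theorems B and A

### Proof of Theorem B

Let $\Sigma$ be the set of $s\notin\operatorname{An}(S)$ with $Z_s$ torsion. Suppose that it is infinite.

**Step 1: reductions.** Suppose that $Z_s$ is torsion and $s$ is not algebraic. The $\overline{\mathbb Q}$-Zariski closure $Y$ of $s$ has positive dimension. Spreading out the rational equivalence shows that a fixed multiple of $\nu$ vanishes on $Y$, so $r(Y)=0$. Hence $\Sigma\subset S(\overline{\mathbb Q})$.

Replace $S$ by a smooth affine open subset of a positive-dimensional component of the Zariski closure of $\Sigma$. Then $\Sigma$ is dense. The set $\operatorname{An}(S)$ is constructible and misses $\Sigma$, so some nonzero regular function on $S_{\mathbb C}$ vanishes on it. Expanding this function in a basis of $\mathbb C$ over $\overline{\mathbb Q}$ gives a nonzero function over $\overline{\mathbb Q}$ that vanishes at all algebraic points of $\operatorname{An}(S)$.

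After shrinking $S$, we may therefore assume that $\operatorname{An}(S)$ is nowhere dense and has no algebraic points. Now $\Sigma$ is the set of all algebraic $s$ with $Z_s$ torsion.

**Step 2: bounded height.** The fibres of $\beta$ are the complex analytic sets $\{s:x\in F^0_s\}$, for real $x\in\mathbb E$. By Lemma 4.2 with $\Gamma=\{x\}$, every point outside $\operatorname{An}(S)$ is isolated in its fibre. The constant rank theorem then shows that $\beta$ is an immersion somewhere.

By Theorem C we may shrink $S$ again so that $\Sigma$ has bounded height. We take $S$ closed in an affine space, with all data defined over a number field $k$. The set $\Sigma$ is stable under $\operatorname{Gal}(\overline{\mathbb Q}/k)$.

Faltings' comparison of heights [Fa] shows that $h_F(A_s)$ is bounded on $\Sigma$. Put $D(s)=[k(s):k]$. Corollary 3.4 gives
$$\operatorname{ord}\nu(s)\ll D(s)^\kappa\qquad\text{for }s\in\Sigma.\tag{3}$$

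Bounded height also gives $\sum_\sigma\log\max\{1,\|s^\sigma\|\}\ll D(s)$, where $s^\sigma$ runs over the conjugates of $s$ over $k$. So there is a compact subset of $S(\mathbb C)$ containing at least half of the conjugates of every $s\in\Sigma$.

**Step 3: counting.** Cover this compact set by finitely many closed coordinate balls, and remove $\operatorname{An}(S)$ from each. By Lemma 4.3, the resulting sets are definable in the o-minimal structure $\mathbb R_{\rm an}$. On each of them, $\beta$ is bounded and definable. Its fibres there are discrete, hence finite.

By cell decomposition, we can divide these sets into finitely many definable pieces $\Omega_j$ such that $\beta$ maps $\Omega_j$ homeomorphically onto a bounded set $X_j\subset V_{\mathbb R}$.

We claim that $X_j$ contains no semialgebraic arc. Otherwise, analytic cell decomposition gives a non-constant real-analytic arc $s(z)$ in $\Omega_j$ such that $x(z)=e(s(z))$ lies on a complex algebraic curve $\Gamma$. Extend $s$ and $x$ holomorphically to a disc. The holomorphic conditions $x(z)\in\Gamma$ and $x(z)\in F^0_{s(z)}$ persist. By Lemma 4.2 the arc meets $\operatorname{An}(S)$, a contradiction.

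The Pila–Wilkie theorem [PW] says that a definable set containing no semialgebraic arc has $O_\epsilon(T^\epsilon)$ rational points of multiplicative height at most $T$, for every $\epsilon>0$.

For $s\in\Sigma$, some $\Omega_j$ contains $\gg D(s)$ conjugates of $s$. By (3), their images in $X_j$ are distinct rational points of height $\ll D(s)^\kappa$. Taking $\epsilon=1/(2\kappa)$ gives $D(s)\ll D(s)^{1/2}$.

Thus $\Sigma$ has bounded degree and bounded height. By Northcott's theorem it is finite, a contradiction. ∎

**Corollary 5.1.** *Suppose that $\dim S>0$, that the moduli map $S\to\mathcal A_g$ is generically finite onto its image, and that some fibre $A_s$ is Hodge generic. If $r(S)>2\dim S$, then the set of $s\in S(\mathbb C)$ with $Z_s$ torsion is not Zariski dense.*

*Proof.* Shrink $S$ so that the moduli map is quasi-finite. Suppose the set is dense. By Theorem B and Lemma 4.3, $\operatorname{An}(S)$ contains a dense Zariski open set. So some anomalous $Y$ passes through a point where both $H_1(A_s)$ and $\mathcal E_s$ have their generic Mumford–Tate groups. These generic groups are then the same on $Y$ as on $S$.

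The connected monodromy group of $H_1$ on $Y$ is normal in $\mathrm{Sp}_{2g}$. It is nontrivial, since the moduli map is not constant on $Y$. So it equals $\mathrm{Sp}_{2g}$. As $2m+1$ is odd, some $\gamma\in G_Y(\mathbb C)$ acts on $V$ by $-1$.

The generic Mumford–Tate group of $\mathcal E$ contains $U_S$ and normalizes $G_Y$. Therefore $G_Y$ contains the commutator of $\gamma$ with any $u\in U_S$, which is translation by $\pm2u$. Hence $U_S\subset U_Y$, and
$$r(Y)\ge r(S)>2\dim S\ge2\dim Y .$$
This contradicts the choice of $Y$. ∎

### Proof of Theorem A

We begin with part 2, where we may assume $\dim S>0$. Choose a dominant, generically finite map $S'\to S$, with $S'$ smooth and irreducible, over which the family of curves and the class $\xi$ are defined. Let $A$ be the relative Jacobian and $Z$ the family of Ceresa cycles. By Torelli's theorem the moduli map is generically finite. As in the proof above, the connected monodromy group of $H=H_1(A_s,\mathbb Q)$ is $\mathrm{Sp}_{2g}$.

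As a representation of this group,
$$V_{\mathbb Q}=\textstyle\bigwedge^3H=V_0\oplus H .$$
The primitive part $V_0$ is irreducible, has dimension $\binom{2g}3-2g$, and is not isomorphic to $H$. So the subrepresentation $U_{S'}$ either lies in $H$ or contains $V_0$.

Suppose it lies in $H$. By Lemma 4.1, $e(s)$ is constant modulo $H_{\mathbb R}$, and this constant is fixed by monodromy. Since $V_0$ has no invariants, the rational affine action on $\mathbb E/H$ has at most one fixed point, which must then be rational. Thus a fixed multiple of $\nu_0$ vanishes on $S'$, and by continuity on $S$. This contradicts the hypothesis.

Hence $V_0\subset U_{S'}$. For $g\ge3$ we get
$$r(S')\ge\binom{2g}3-2g>6g-6\ge2\dim S' .$$
Corollary 5.1 now proves part 2.

Part 1 is the case $S=\mathcal M_g$. Its hypotheses hold because a very general curve is Hodge generic and, by Ceresa's theorem, has $\nu_0$ of infinite order.

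For part 3, the points in question are algebraic, by the spreading-out argument of Step 1. If there were infinitely many, they would be dense in some positive-dimensional irreducible subvariety $S$ over $\overline{\mathbb Q}$. By part 2, $\nu_0$ would be torsion at every point of $S$, so these points would not be isolated. ∎
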